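\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Z}{\mathsf Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathsf h}
\newcommand{\E}{\mathrm E}
\newcommand{\D}{\mathsf D}
\newcommand{\dY}{\mathsf d_\Y}
\newcommand{\dd}{\mathrm d}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}[1]{|\dd #1|_{\rm HS}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\CAT}{{\rm CAT}}
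\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{Harmonic map heat flow and the Bochner inequality for non-harmonic maps between $\RCD$ spaces and $\CAT$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Bochner--Eells--Sampson inequality, with its dimensional term, for every map with square integrable Laplacian from an $\RCD(K,N)$ space, $N\in[1,\infty]$, to a $\CAT(0)$ space. This answers a question of Gigli. We deduce it from a regularity theory for the harmonic map heat flow: the flow is a limit of iterated barycenters of the heat kernel, and it satisfies the Bakry--\'Emery and Bakry--Ledoux estimates with the constants of the linear theory. In particular it turns bounded maps into Lipschitz maps, also in infinite dimension. We further obtain the inequality for $\CAT(1)$ targets, with no restriction on the image, and the sharp Lichnerowicz inequality for $\CAT(0)$-valued maps.
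\end{abstract}
\tableofcontents

\section{Introduction}
Our subject is the second order calculus of maps from $\RCD(K,N)$ spaces to $\CAT(\kappa)$ spaces. The first class, introduced in \cite{AGS14} for $N=\infty$ and in \cite{Gig15} for finite $N$, is formed by the metric measure spaces with linear heat flow which have, in a synthetic sense, Ricci curvature at least $K$ and dimension at most $N$. The second is formed by the metric spaces whose triangles are at least as thin as those of the model surface of curvature $\kappa$, see \cite{BH99}.

The two conditions meet in the formula of Eells and Sampson \cite{ES64}. If $u$ is any smooth map between Riemannian manifolds, $\Delta u$ is its tension field and $\mathcal R$ is the curvature tensor of the target, then
\begin{equation}\label{eq:smooth}
\Delta\frac{\hs u^2}{2}=|\nabla\dd u|_{\rm HS}^2+\langle\dd u,\nabla\Delta u\rangle+{\rm Ric}(\dd u,\dd u)-\sum_{i,j}\langle\mathcal R(u_*e_i,u_*e_j)u_*e_j,u_*e_i\rangle .
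\end{equation}
Here $\langle\dd u,\nabla\Delta u\rangle=\dive(\dd u^*\Delta u)-|\Delta u|^2$, and in dimension at most $N$ the Hessian term dominates both $|\nabla\hs u|^2$ and $|\Delta u|^2/N$. For harmonic maps \eqref{eq:smooth} yields Lipschitz estimates. Much of its use, however, comes from its validity for \emph{all} maps. Eells and Sampson apply it along the heat flow, Lichnerowicz's theorem applies it to eigenfunctions, and the $\RCD(K,N)$ condition is itself characterized by the resulting inequality for non-harmonic functions \cite{EKS15}.

For singular targets, the Lipschitz continuity of harmonic maps was proved in \cite{KS93} on smooth domains, in \cite{ZZ18} on Alexandrov spaces, and in \cite{Gig23,MS22} on $\RCD(K,N)$ spaces. Gennaioli \cite{Gen26} recently extended the last result from $\CAT(0)$ targets to small balls of $\CAT(1)$ spaces. Following \cite{ZZZ19}, the papers \cite{Gig23,MS22,Gen26} give a variant of \eqref{eq:smooth} for harmonic maps, with the local Lipschitz constant in place of $\hs u$. The Hilbert--Schmidt norm is treated, for harmonic maps on smooth domains, in \cite{Fre19,FZ20}. The heat flow was constructed as a gradient flow in \cite{May98}. Its Lipschitz regularity was obtained in \cite{LSSW26,ZZ26,LW26} on smooth domains and in \cite{HZZ26} on $\RCD(K,N)$ spaces, where a parabolic inequality for the local Lipschitz constant is also proved; see also \cite{HW26}. All these regularity results require $N<\infty$.

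A Laplacian for general $\CAT(0)$-valued maps was defined by Gigli and Nobili \cite{GN21}. At the end of the introduction of \cite{Gig23}, Gigli asks for the inequality with the Hilbert--Schmidt norm and, as the more important problem, for a version of it valid for non-harmonic maps. We solve this second problem.

We use neither the Hopf--Lax semigroup nor Moser iteration. We study instead the map $T_su$ which sends $x$ to the barycenter of the image under $u$ of the heat kernel at $x$. Averages of this kind go back to Jost \cite{Jos94}, and Sturm \cite{Stu05} iterated them to construct a nonlinear semigroup which preserves Lipschitz maps. Our main observation is that at almost every point the differential of $T_su$ is controlled by those of the \emph{linear} heat flows of the functions $G\circ u$, where $G$ ranges over the $1$-Lipschitz maps from the target to Euclidean spaces. The linear gradient estimates therefore pass to $T_s$ with no loss. Since no constant is lost they can be iterated, and they also identify the limit of the iterates with the gradient flow of the energy.

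Let $\h_t$ be the linear heat flow, and put
\[
I(t):=\int_0^te^{2Kr}\de r,\qquad c_N(t):=\frac{2t^2}{N I(t)}.
\]
The energy $\E(u)=\frac12\int\hs u^2\de\m$ and the Laplacian are defined in Section~\ref{sec:prel}. For $N<\infty$ they are, up to normalization, those of \cite{GT21,GN21}. Our first result is the following.

\begin{theorem}\label{thm:flow}
Let $(\X,\mathsf d,\m)$ be an $\RCD(K,N)$ space with $N\in[1,\infty]$, let $\Y$ be a $\CAT(0)$ space, and let $(u_t)$ be the gradient flow of $\E$ starting from $u\in L^2(\X,\Y)$. For every $t>0$ the following hold.
\begin{itemize}
\item[(i)] $u_t=\lim_{n\to\infty}(T_{t/n})^nu$ in $L^2(\X,\Y)$. If $u$ is Lipschitz, then $\Lip(u_t)\le e^{-Kt}\Lip(u)$.
\item[(ii)] For every $q\in\Y$,
\[
2I(t)\hs{u_t}^2\le\h_t\big(\dY^2(u,q)\big)-\dY^2(u_t,q)\qquad\m\text{-a.e.}
\]
In particular, if $u$ takes values in a ball of radius $R$, then $u_t$ is $R/\sqrt{2I(t)}$-Lipschitz.
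\item[(iii)] If $\E(u)<\infty$, then $\m$-a.e.
\begin{align}
\hs{u_t}&\le e^{-Kt}\h_t\big(\hs u\big),\label{eq:BEflow}\\
\hs{u_t}^2+c_N(t)|\Delta u_t|^2&\le e^{-2Kt}\h_t\big(\hs u^2\big).\label{eq:BLflow}
\end{align}
\end{itemize}
\end{theorem}

Localizing these estimates and differentiating them at $t=0$, we obtain the answer to Gigli's question.

\begin{theorem}\label{thm:bochner}
Let $\X,\Y$ be as above, let $\Omega\subset\X$ be open, and let $u$ be a map of finite energy with Laplacian in $L^2(\Omega)$. Then $\hs u\in W^{1,2}_{\rm loc}(\Omega)$ and, weakly in $\Omega$,
\begin{equation}\label{eq:bochner}
\Delta\frac{\hs u^2}{2}\ge\max\Big\{\big|\nabla\hs u\big|^2,\frac{|\Delta u|^2}{N}\Big\}+\langle\dd u,\nabla\Delta u\rangle+K\hs u^2,
\end{equation}
where $\langle\dd u,\nabla\Delta u\rangle:=\dive(\dd u^*\Delta u)-|\Delta u|^2$.
\end{theorem}

For $\Y=\R$ this contains the Bochner inequality of \cite{EKS15}, so $K$ and $N$ cannot be improved. To our knowledge, for general $\CAT(0)$ targets \eqref{eq:BLflow} and \eqref{eq:bochner} are new even on smooth domains. We do not construct a tensor $\nabla\dd u$: the Hessian appears only through its two lower bounds.

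Since harmonicity is not required, positive upper curvature bounds are reached by passing to the cone. By scaling it suffices to consider $\kappa=1$.

\begin{theorem}\label{thm:cat1}
Let $\Z$ be a $\CAT(1)$ space, regarded as the unit sphere of its Euclidean cone $\Y$. Let $u:\X\to\Z$ have finite energy and $\hs u\in L^4(\Omega)$. Suppose that
\[
\sigma_0:=\limsup\frac{(\E(u)-\E(z))^+}{\|\dY(u,z)\|_{L^2}}<\infty,
\]
the limit being taken as $z\to u$ uniformly among $\Z$-valued maps with $\dY(u,z)\in W^{1,2}_0(\Omega)$. Then $u:\X\to\Y$ has Laplacian in $L^2(\Omega)$, and there is a function $\tau\ge0$ with $\|\tau\|_{L^2(\Omega)}\le\sigma_0$ such that, in $\Omega$, $|\Delta u|^2=\tau^2+\hs u^4$ and $|\dd u^*\Delta u|\le\tau\hs u$. Consequently, weakly in $\Omega$,
\[
\Delta\frac{\hs u^2}{2}\ge\max\Big\{\big|\nabla\hs u\big|^2,\frac{\tau^2+\hs u^4}{N}\Big\}+\dive(\dd u^*\Delta u)-\tau^2+K\hs u^2-\hs u^4 .
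\]
\end{theorem}

The function $\tau$ plays the role of the norm of the tension field in $\Z$, and equality holds for the identity of $\mathbb S^N$. The harmonic maps of \cite{Gen26} are locally Lipschitz by the main theorem there, so on relatively compact subsets they fall under the case $\sigma_0=0$.

Our last result is a nonlinear spectral gap. It does not follow from the scalar one: already for graphs, a linear spectral gap does not control the gap with $\CAT(0)$ targets \cite{Kon12}.

\begin{corollary}\label{cor:gap}
Let $\X$ be $\RCD(K,N)$ with $K>0$ and $N\in(1,\infty]$, and let $\Y$ be $\CAT(0)$. Then every $u\in L^2(\X,\Y)$ of finite energy satisfies
\[
\inf_{q\in\Y}\int\dY^2(u,q)\de\m\le\frac{1-1/N}{K}\int\hs u^2\de\m .
\]
\end{corollary}

Section~\ref{sec:prel} collects the definitions and the known results that we use. In Section~\ref{sec:main} we study the differential and the operators $T_s$, and then prove the statements above in order.

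\section{Preliminaries}\label{sec:prel}
From now on $\X$ is $\RCD(K,N)$, with $N\in[1,\infty]$ and $\m$ of full support. Targets are complete and separable, and $\Y$ is $\CAT(0)$. We fix $o\in\Y$ and a countable dense set $Q\subset\Y$ containing $o$. We write $\Lip_c(\Omega)$ for the Lipschitz functions whose support is bounded and at positive distance from $\X\setminus\Omega$. These are the test functions in weak inequalities, and $W^{1,2}_0(\Omega)$ is their closure in $W^{1,2}(\X)$.

Let $S^2$ be the class of functions which are square integrable on bounded sets and have a weak upper gradient in $L^2(\X)$. Using a local orthonormal basis of the tangent module \cite{Gig18}, we regard the gradient of $f\in S^2$ as an element of $L^2(\X;\ell^2)$. The gradient is linear, is local and obeys the chain rule. It is also closed: if $f_k\to f$ in $L^2$ on bounded sets and $(\nabla f_k)$ is bounded in $L^2$, then $f\in S^2$ and $\nabla f_k\rightharpoonup\nabla f$. A function with $|\nabla f|\le L$ has an $L$-Lipschitz representative.

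The heat flow is given by symmetric probability kernels $p_s(x,\dd y)$, which satisfy $W_1(p_s(x,\cdot),p_s(x',\cdot))\le e^{-Ks}\mathsf d(x,x')$. The following estimates are taken from \cite{AGS14}, \cite{Sav14} and \cite{EKS15} respectively.

\begin{theorem}
Let $s>0$. For $F\in L^2(\X;\R^m)$ in \eqref{eq:rev}, and for $F\in W^{1,2}(\X;\R^m)$ in \eqref{eq:BE} and \eqref{eq:BL}, we have $\m$-a.e.
\begin{align}
2I(s)\hs{\h_sF}^2&\le\h_s(|F|^2)-|\h_sF|^2,\label{eq:rev}\\
\hs{\h_sF}&\le e^{-Ks}\h_s(\hs F),\label{eq:BE}\\
\hs{\h_sF}^2+c_N(s)|\Delta\h_sF|^2&\le e^{-2Ks}\h_s(\hs F^2).\label{eq:BL}
\end{align}
\end{theorem}

The references treat $m=1$. The general case follows by summing over the components, using Minkowski's inequality for \eqref{eq:BE}.

We shall use the symmetric measure $\mu_s:=\frac1{2s}p_s(x,\dd y)\m(\dd x)$ and the functions
\[
\Gamma_s(f,f')(x):=\frac1{2s}\int(f(y)-f(x))(f'(y)-f'(x))\,p_s(x,\dd y).
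\]
By the spectral theorem $\int\Gamma_s(f,f)\de\m\uparrow\int|\nabla f|^2\de\m$ as $s\downarrow0$ for every $f\in L^2$, the limit being infinite if $f\notin W^{1,2}$. We have $2s\Gamma_s(f,f)=(\h_sf^2-f^2)-2f(\h_sf-f)$, and $\Delta f^2=2f\Delta f+2|\nabla f|^2$ for $f\in D(\Delta)$. By density and polarization it follows that
\begin{equation}\label{eq:Gamma}
\Gamma_s(f,f')\to\nabla f\cdot\nabla f'\quad\text{in }L^1\qquad\text{for all }f,f'\in W^{1,2}.
\end{equation}
The same identities show that $\Gamma_s(f,f)$ is uniformly bounded if $f,|\nabla f|,\Delta f\in L^\infty$.

For the next facts about $\Y$ see \cite{BH99,Stu03}. For every geodesic $(p_t)_{t\in[0,1]}$ and all points $p,p',q,q'$,
\begin{gather}
\dY^2(p_t,q)\le(1-t)\dY^2(p_0,q)+t\dY^2(p_1,q)-t(1-t)\dY^2(p_0,p_1),\label{eq:conv}\\
\big|\dY^2(p,q)-\dY^2(p,q')-\dY^2(p',q)+\dY^2(p',q')\big|\le2\dY(p,p')\dY(q,q').\label{eq:resh}
\end{gather}
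The second is Reshetnyak's inequality. A probability measure $\nu$ with finite second moment has a barycenter $b$, which is a $1$-Lipschitz function of $\nu$ for the distance $W_1$ and satisfies
\begin{equation}\label{eq:var}
\int\dY^2(q,\cdot)\de\nu\ge\dY^2(q,b)+\int\dY^2(b,\cdot)\de\nu\qquad\text{for all }q\in\Y.
\end{equation}

The space $L^2(\X,\Y)$ of Borel maps with $\dY(u,o)\in L^2$ is $\CAT(0)$ for the distance $\D(u,z):=\|\dY(u,z)\|_{L^2}$. Its elements with finitely many values, which we call \emph{simple}, are dense. We define $T_su(x)$ as the barycenter of $u_*p_s(x,\cdot)$. Then
\begin{equation}\label{eq:contr}
\dY(T_su,T_sz)\le\h_s\big(\dY(u,z)\big),
\end{equation}
so $T_s$ is $1$-Lipschitz on $L^2(\X,\Y)$. The curve $s\mapsto T_su$ is continuous and tends to $u$ as $s\downarrow0$, because this is true for simple maps.

We next recall the theory of gradient flows, see \cite{May98} and \cite[Theorems 2.4.15 and 4.0.4]{AGS08}.

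\begin{theorem}\label{thm:GF}
Let $\mathcal E:L^2(\X,\Y)\to[0,\infty]$ be convex and lower semicontinuous, with slope $|\partial\mathcal E|(u):=\sup_{z\ne u}(\mathcal E(u)-\mathcal E(z))^+/\D(u,z)$. From every $u_0$ in the closure of $\{\mathcal E<\infty\}$ there starts a unique gradient flow $(u_t)$. It is continuous on $[0,\infty)$, locally Lipschitz on $(0,\infty)$, and a $1$-Lipschitz function of $u_0$, and
\begin{equation}\label{eq:EVI}
\D^2(u_{t+h},z)-\D^2(u_t,z)\le2h\big(\mathcal E(z)-\mathcal E(u_{t+h})\big)\qquad\text{for all $z$, $t\ge0$, $h>0$.}
\end{equation}
The slope $\sigma_t:=|\partial\mathcal E|(u_t)$ is non-increasing, right continuous, finite for $t>0$, and a.e.\ equal to the speed of the flow. Moreover $\mathcal E(u_s)=\mathcal E(u_t)+\int_s^t\sigma_r^2\de r$ for $0\le s<t$.
\end{theorem}

\begin{definition}[Differential and energy]
A Borel map $u:\X\to\Y$ is \emph{Sobolev} if $\dY(u,q)\in S^2$ for every $q\in Q$ and $\sup_{q\in Q}|\nabla\dY(u,q)|\in L^2$. In this case, for $v\in\ell^2$ and $q\in Q$, we set
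\[
|\dd u(v)|:=\sup_{q\in Q}\nabla\dY(u,q)\cdot v,\qquad
\hs u^2:=\sum_i|\dd u(e_i)|^2,\qquad
\xi^u(q):=-\dY(u,q)\nabla\dY(u,q),
\]
where $(e_i)$ is the standard basis of $\ell^2$. For $u\in L^2(\X,\Y)$ we let $\E(u):=\frac12\int\hs u^2\de\m$ if $u$ is Sobolev, and $\E(u):=\infty$ otherwise.
\end{definition}

For $N<\infty$, the function $v\mapsto|\dd u(v)|$ is the metric differential of \cite{GT21}, and $2\E$ is $n+2$ times the Korevaar--Schoen energy, $n$ being the essential dimension \cite[Theorem 3.13 and Proposition 6.7]{GT21}. In the smooth case $\xi^u(q)\cdot v=\langle\dd u(v),\exp_u^{-1}q\rangle$. Proposition~\ref{prop:structure} will extend $\xi^u$, at a.e.\ point, to a Lipschitz map on $\Y$, so that the vector field $\xi^u(z)$ makes sense for every $z\in L^2(\X,\Y)$.

\begin{definition}[Laplacian]\label{def:lap}
Let $\E(u)<\infty$ and let $\Omega\subset\X$ be open. A map $z$ is \emph{admissible} if $\E(z)<\infty$ and $\dY(u,z)\in W^{1,2}_0(\Omega)$. Let $\E_\Omega$ be equal to $\E$ on admissible maps and to $\infty$ elsewhere. We say that $u$ has \emph{Laplacian in $L^2(\Omega)$} if $|\partial\E_\Omega|(u)<\infty$. Denoting by $(w_t)$ the gradient flow of $\E_\Omega$ from $u$, we then set
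\[
|\Delta u|:=\lim_{t\downarrow0}\frac{\dY(u,w_t)}t\ \text{ in }L^2,\qquad
\dd u^*\Delta u:=\lim_{t\downarrow0}\frac{\xi^u(w_t)}t\ \text{ in }L^1.
\]
\end{definition}

This definition is justified in Lemma~\ref{lem:lap}. Note that $\E_\X=\E$. The Laplacian of \cite{GN21} is the initial velocity of $(w_t)$, a section of the tangent cones of $\Y$ along $u$. The two limits above are its norm and its pairing with $\dd u$, which is all we need.

\section{Main results}\label{sec:main}
We begin with three facts about the differential. Their proofs use only that the gradient is linear, local and closed and obeys the chain rule. We denote by $|D^-f|(p):=\limsup_{p'\to p}(f(p)-f(p'))^+/\dY(p,p')$ the descending slope.

\begin{lemma}\label{lem:chain}
Let $u$ be Sobolev and let $f:\Y\to\R$ be Lipschitz. Then $f\circ u\in S^2$ and, at a.e.\ point,
\[
|\nabla(f\circ u)\cdot v|\le|D^-f|(u)\,|\dd u(v)|\qquad\text{for all }v\in\ell^2.
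\]
\end{lemma}

\begin{proof}
Let $f$ be $L$-Lipschitz and $Q=\{q_j\}$. The functions $f_k:=\min_{j\le k}(f(q_j)+L\dY(\cdot,q_j))$ decrease to $f$, and by locality $\nabla(f_k\circ u)$ is a.e.\ one of the vectors $L\nabla\dY(u,q_j)$. Passing to the weak limit, and doing the same for $-f$, we get $|\nabla(f\circ u)\cdot v|\le L|\dd u(v)|$ a.e., first for countably many $v$ and then for all $v$ by continuity.

Now, for $q\in Q$ and rational $L,r>0$, let $S$ be the set of $p\in B_r(q)$ such that $f(p')\ge f(p)-L\dY(p,p')$ for all $p'\in B_r(q)$. The restriction of $f$ to $S$ has an $L$-Lipschitz extension, so by locality the previous bound holds a.e.\ on $u^{-1}(S)$. For fixed $L$, these countably many sets cover $\{|D^-f|<L\}$.
\end{proof}

Taking $f=\dY(\cdot,q)$ we see that $|\dd u(\cdot)|$ is a continuous seminorm. If $G:\Y\to\R^m$ is $1$-Lipschitz, then applying the lemma to $\theta\cdot G$ for a countable dense set of unit vectors $\theta$ gives
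\begin{equation}\label{eq:chain}
|\dd(G\circ u)(v)|\le|\dd u(v)|,\qquad\hs{(G\circ u)}\le\hs u .
\end{equation}

The parallelogram law in the next statement goes back to \cite{KS93}, see also \cite{DGPS21,GT21}. We give a proof which does not need finite dimension.

\begin{proposition}\label{prop:structure}
Let $u$ be Sobolev. For a.e.\ $x$ there are a bounded symmetric operator $A_x$ on $\ell^2$ and a $1$-Lipschitz map $G_x:\Y\to\ell^2$ such that, at $x$,
\[
|\dd u(v)|=|A_xv|,\qquad\xi^u(q)=A_xG_x(q)\qquad\text{for all }v\in\ell^2,\ q\in Q.
\]
If $\xi^u$ is extended to $\Y$ by this formula, then $\xi^u(q_t)=t\,\xi^u(q_1)$ for every geodesic $(q_t)_{t\in[0,1]}$ with $q_0=u(x)$.
\end{proposition}

\begin{proof}
Write $p=u(x)$, $\xi=\xi^u$ and $n(v)=|\dd u(v)|$. Apply Lemma~\ref{lem:chain}, after truncating the distances, to $f=\frac12(a\dY^2(\cdot,q)+a'\dY^2(\cdot,q'))$. For a.e.\ $x$ we get
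\begin{equation}\label{eq:slope}
|(a\xi(q)+a'\xi(q'))\cdot v|\le|D^-f|(p)\,n(v)
\end{equation}
for all $q,q'\in Q$, $a,a'\in\mathbb Q$ and $v\in\ell^2$. By \eqref{eq:resh}, the case $a=-a'=1$ gives
\begin{equation}\label{eq:xilip}
|(\xi(q)-\xi(q'))\cdot v|\le\dY(q,q')\,n(v).
\end{equation}
Hence $\xi$ extends continuously to $\Y$. By \eqref{eq:resh} again, both sides of \eqref{eq:slope} are continuous in $(q,q',a,a')$, so \eqref{eq:slope} holds for all values of these parameters.

Let $(q_t)$ be a geodesic of length $\ell$ starting from $p$, and let $t\in(0,1)$. Then
\[
\dY^2(\cdot,q_1)\le\big(\dY(\cdot,q_t)+(1-t)\ell\big)^2\le t^{-1}\dY^2(\cdot,q_t)+(1-t)\ell^2,
\]
with equality at $p$. Thus $t^{-1}\dY^2(\cdot,q_t)-\dY^2(\cdot,q_1)$ has a minimum at $p$, and \eqref{eq:slope} gives $\xi(q_t)=t\xi(q_1)$.

Now let $q,q'\ne p$ and $a,a'\ge0$. Put $\theta=\angle_p(q,q')$, $\eta=\xi(q)/\dY(p,q)$ and $\eta'=\xi(q')/\dY(p,q')$. We claim that
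\[
|(a\eta\pm a'\eta')\cdot v|\le(a^2+a'^2\pm2aa'\cos\theta)^{1/2}\,n(v).
\]
For the minus sign, apply \eqref{eq:xilip} to the points at distance $\eps a$ and $\eps a'$ from $p$ on the geodesics to $q$ and $q'$, divide by $\eps$ and let $\eps\downarrow0$. For the plus sign, use \eqref{eq:slope} with the coefficients $a/\dY(p,q)$ and $a'/\dY(p,q')$. By the $\CAT(0)$ law of cosines, the corresponding $f$ satisfies
\[
f(p)-f(p')\le(a\cos\alpha+a'\cos\alpha')\,\dY(p,p'),\qquad\alpha=\angle_p(p',q),\quad\alpha'=\angle_p(p',q').
\]
Since $\alpha+\alpha'\ge\theta$, we may decrease $\alpha,\alpha'$ until their sum is $\theta$, and the claim follows from the Cauchy--Schwarz inequality in the plane.

The claim implies
\[
a\eta\cdot(v+v')+a'\eta'\cdot(v-v')\le\sqrt{2(a^2+a'^2)}\,\sqrt{n(v)^2+n(v')^2}.
\]
For $q\in Q$ we have $\eta=-\nabla\dY(u,q)$, while $\nabla\dY(u,q)=0$ a.e.\ on $\{u=q\}$. Choosing $a=n(v+v')$, $a'=n(v-v')$ and taking the supremum over $q,q'$, we find
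\[
n(v+v')^2+n(v-v')^2\le2n(v)^2+2n(v')^2.
\]
Applied to $(v\pm v')/2$ this gives the opposite inequality, so $n(v)=|A_xv|$ for a bounded symmetric $A_x$. Since $\xi(p)=0$, by \eqref{eq:xilip} the functional $A_xv\mapsto\xi(q)\cdot v$ is represented by a unique $G_x(q)$ in the closure of the range of $A_x$, and $G_x$ is $1$-Lipschitz.
\end{proof}

In particular $\hs u=|A_x|_{\rm HS}$ does not depend on the basis, and
\begin{equation}\label{eq:xi}
|\xi^u(z)-\xi^u(z')|\le\hs u\,\dY(z,z').
\end{equation}

\begin{lemma}\label{lem:lsc}
If $u^k\to u$ in $L^2(\X,\Y)$ and $\hs{u^k}\rightharpoonup g$ in $L^2$, then $u$ is Sobolev and $\hs u\le g$.
\end{lemma}

\begin{proof}
Along a subsequence $(|\dd u^k(e_i)|)_i$ converges weakly in $L^2(\X;\ell^2)$ to some $\nu=(\nu_i)$, and $|\nu|\le g$. As the gradient is closed, $|\nabla\dY(u,q)\cdot e_i|\le\nu_i$ for all $q\in Q$ and all $i$.
\end{proof}

To obtain the dimensional term we treat time as an additional variable. Let $N<\infty$ and $0<a<b$. On $\X\times[a,b]$ the operator $(\nabla,\sqrt{c_N(s)}\,\partial_s)$ has the four properties of the gradient listed above, so the three previous results hold for it. The squared Hilbert--Schmidt norm of a map $U(x,s)=U_s(x)$ is then
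\[
\hs{U_s}^2+c_N(s)|\partial_sU|^2,\qquad\text{where}\quad|\partial_sU|:=\sup_{q\in Q}|\partial_s\dY(U,q)|.
\]

\begin{lemma}\label{lem:curves}
Let $N<\infty$, $\E(u)<\infty$ and $H_s:=e^{-2Ks}\h_s(\hs u^2)$. For a continuous curve $(U_s)_{s>0}$ in $L^2(\X,\Y)$ the following are equivalent.
\begin{itemize}
\item[(a)] $U$ is Sobolev on every $\X\times[a,b]$, and $\hs{U_s}^2+c_N(s)|\partial_sU|^2\le H_s$ a.e.
\item[(b)] The curve is locally Lipschitz. For every $s>0$ the map $U_s$ is Sobolev, and every weak $L^2$ limit point $\zeta$ of $\dY(U_s,U_{s+\eps})/\eps$, as $\eps\downarrow0$, satisfies $\hs{U_s}^2+c_N(s)\zeta^2\le H_s$ a.e.
\end{itemize}
In this case we say that the curve is \emph{controlled by $u$}.
\end{lemma}

\begin{proof}
Assume (b). The curves $s\mapsto\dY(U_s,q)-\dY(o,q)$, $q\in Q$, are locally Lipschitz in $L^2$. For a.e.\ $s$ they are all differentiable, with derivatives bounded in modulus by any $\zeta$ as in (b). This gives (a).

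Assume (a). Then $\dY(U_s,U_{s+\eps})\le\int_s^{s+\eps}|\partial_rU|\de r$, so the curve is locally Lipschitz, and for bounded $\varphi\ge0$
\[
\frac1\eps\int_s^{s+\eps}\!\!\int\varphi\hs{U_r}^2\de\m\de r+\min_{[s,s+\eps]}c_N\int\varphi\frac{\dY^2(U_s,U_{s+\eps})}{\eps^2}\de\m\le\frac1\eps\int_s^{s+\eps}\!\!\int\varphi H_r\de\m\de r.
\]
Let $\eps\downarrow0$, using Lemma~\ref{lem:lsc} and the continuity of $r\mapsto H_r$ in $L^1$.
\end{proof}

The next proposition is the heart of the paper. As in the barycenter method of \cite{BCG95}, the differential of a barycenter is bounded by differentiating the condition which defines it. Here the differentiation is carried out with Minty's change of variables for monotone maps. We set
\[
\D_s^2(u,z):=\iint\dY^2(u(y),z(x))\,p_s(x,\dd y)\de\m(x),\qquad J(s):=\int_0^se^{-Kr}\de r.
\]

\begin{proposition}\label{prop:smoothing}
For $u\in L^2(\X,\Y)$ and $s>0$, the map $T_su$ is Sobolev and, for a.e.\ $x$,
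\begin{equation}\label{eq:T1}
2I(s)\hs{T_su}^2(x)\le\int\dY^2(u(y),T_su(x))\,p_s(x,\dd y).
\end{equation}
If $u$ and $z$ have finite energy, then
\begin{align}
\hs{T_su}&\le e^{-Ks}\h_s(\hs u),\label{eq:T2}\\
\D_s^2(u,z)&\le\D^2(u,z)+2J(s)\big(\E(u)+\E(z)\big).\label{eq:T3}
\end{align}
If moreover $N<\infty$, then the curve $s\mapsto T_su$ is controlled by $u$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the class of $1$-Lipschitz maps from $\Y$ to some $\R^m$ which vanish at $o$. Say that $H\in L^2$ is a \emph{linear bound} at time $s$ if $\hs{\h_s(G\circ u)}\le H$ a.e.\ for each $G\in\mathcal G$.

\emph{Step 1: simple maps.} Let $u'$ be simple, with values among the distinct points $q_0=o,q_1,\dots,q_m$, and let $\omega_j:=\h_s\mathbf 1_{\{u'=q_j\}}$, so that $\sum_j\omega_j=1$. For a $1$-Lipschitz map $G:\Y\to\ell^2$ put
\[
B_G(x):=\sum_jG(q_j)\otimes\nabla\omega_j(x).
\]
If $H$ is a linear bound, then for a.e.\ $x$ we have, simultaneously for \emph{all} such $G$,
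\begin{equation}\label{eq:allG}
|B_G(x)|_{\rm HS}\le H(x)+\Big(\frac{\h_s(\dY^2(u,u'))(x)}{2I(s)}\Big)^{1/2}.
\end{equation}
Indeed, $B_G$ does not change if we subtract $G(o)$ from $G$ and then project onto the span of the points $G(q_j)$. We may thus assume that $G\in\mathcal G$ takes values in $\R^m$. Then $B_G=\dd\h_s(G\circ u')$, and \eqref{eq:allG} holds a.e.\ by \eqref{eq:rev} applied to $G\circ u'-G\circ u$. Since $B_G(x)$ is a continuous function of the finitely many points $G(q_j)\in\R^m$, countably many $G$ suffice.

\emph{Step 2: every linear bound dominates $\hs{T_su}$.} The map $w:=T_su'$ is a Lipschitz function of $\omega=(\omega_j)$, so it is bounded and Sobolev. Put $\rho_j:=-\frac12\dY^2(w,q_j)$, so that $\nabla\rho_j=\xi^w(q_j)$. Use \eqref{eq:var} at $x$ with $q=w(x')$ and at $x'$ with $q=w(x)$. Adding the two inequalities, we obtain
\[
\dY^2(w(x),w(x'))\le(\omega(x)-\omega(x'))\cdot(\rho(x)-\rho(x')).
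\]
Hence, for $q\in Q$, the map $(\omega-\rho,2\dY(w,q))$ is a $1$-Lipschitz function of $\omega+\rho$. Kirszbraun's theorem and \eqref{eq:chain}, used for a Euclidean target, give
\[
|\dd\omega(v)-\dd\rho(v)|^2+4(\nabla\dY(w,q)\cdot v)^2\le|\dd\omega(v)+\dd\rho(v)|^2.
\]
Take the supremum over $q$, and let $A_x,G_x$ be given by Proposition~\ref{prop:structure} for $w$. Then
\[
|A_xv|^2\le\sum_j(\nabla\omega_j\cdot v)\big(G_x(q_j)\cdot A_xv\big)=B_{G_x}v\cdot A_xv.
\]
Thus $|A_xv|\le|B_{G_x}v|$ for all $v$, and $\hs w$ is bounded by the right-hand side of \eqref{eq:allG}. As $u'\to u$ this side converges to $H$ in $L^2$. By \eqref{eq:contr} and Lemma~\ref{lem:lsc} we get $\hs{T_su}\le H$.

\emph{Step 3: the gradient estimates.} For $G\in\mathcal G$, the variance of $G\circ u$ under $p_s(x,\cdot)$ is at most the mean of $|G\circ u-G(T_su(x))|^2$, hence at most the right-hand side of \eqref{eq:T1}. So \eqref{eq:T1} follows from \eqref{eq:rev} and Step 2. By \eqref{eq:BE} and \eqref{eq:chain}, $e^{-Ks}\h_s(\hs u)$ is a linear bound, which proves \eqref{eq:T2}.

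If $N<\infty$, repeat Steps 1 and 2 on $\X\times[a,b]$ with the operator $(\nabla,\sqrt{c_N(s)}\,\partial_s)$. By \eqref{eq:BL} and \eqref{eq:chain}, the function $H_s^{1/2}$ of Lemma~\ref{lem:curves} is a linear bound. The error in \eqref{eq:allG} changes only by a constant factor. Indeed, \eqref{eq:BL} applied to $\h_{s/2}F$ and \eqref{eq:rev} give $|\Delta\h_sF|^2\le C\h_s(|F|^2)$ for $s\in[a,b]$. We obtain (a) of Lemma~\ref{lem:curves}.

\emph{Step 4: proof of \eqref{eq:T3}.} With $u'$ as in Step 1, let
\[
\psi_j:=\tfrac12\big(\dY^2(z,o)+\dY^2(q_j,o)-\dY^2(z,q_j)\big).
\]
By \eqref{eq:resh} this is a Lipschitz function of $z$ vanishing at $o$. So $\psi_j\in W^{1,2}$, with $\nabla\psi_j=\xi^z(q_j)-\xi^z(o)$. For $r\ge0$, with $\D_0=\D$, we have
\[
\D_r^2(u',z)=\D^2(u',o)+\D^2(z,o)-2\sum_{j\ge1}\int\psi_j\,\h_r\mathbf 1_{\{u'=q_j\}}\de\m.
\]
Let now $A_x,G_x$ be given by Proposition~\ref{prop:structure} for $z$, and compute $\omega_j$ and $B_G$ at time $r>0$. Using $\sum_{j\ge0}\nabla\omega_j=0$, and then \eqref{eq:allG} with $H=e^{-Kr}\h_r(\hs u)$, we get
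\begin{align*}
\frac{\dd}{\dd r}\D_r^2(u',z)&=2\int\sum_{j\ge0}\xi^z(q_j)\cdot\nabla\omega_j\de\m=2\int\langle A_x,B_{G_x}\rangle_{\rm HS}\de\m\\
&\le2\sqrt{2\E(z)}\,\Big(e^{-Kr}\sqrt{2\E(u)}+\frac{\D(u,u')}{\sqrt{2I(r)}}\Big).
\end{align*}
The function $I^{-1/2}$ is integrable at $0$. Integrate over $(0,s)$, let $u'\to u$, and use $2\sqrt{\E(u)\E(z)}\le\E(u)+\E(z)$.
\end{proof}

\begin{corollary}\label{cor:energy}
For $u\in L^2(\X,\Y)$ let $e_s[u](x):=\frac1{2s}\int\dY^2(u(x),u(y))\,p_s(x,\dd y)$. Then
\[
2\E(u)=\lim_{s\downarrow0}\int e_s[u]\de\m,
\]
and if this is finite then $e_s[u]\to\hs u^2$ in $L^1$. The functionals $\E$ and $\E_\Omega$ are convex and lower semicontinuous, and $\{\E<\infty\}$ is dense.
\end{corollary}

\begin{proof}
By \eqref{eq:T3} with $z=u$, we have $\limsup\int e_s[u]\de\m\le2\E(u)$. By \eqref{eq:var} and \eqref{eq:T1}, $s\,e_s[u]\ge I(s)\hs{T_su}^2$. Since $T_su\to u$, Lemma~\ref{lem:lsc} shows that every weak $L^2$ limit point of $\sqrt{e_s[u]}$ dominates $\hs u$. This proves the formula for $\E$, and the strong convergence of $\sqrt{e_s[u]}$ when $\E(u)<\infty$.

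As $\dY^2$ is convex on $\Y\times\Y$, it follows that $\hs u^2$ is pointwise convex along geodesics of $L^2(\X,\Y)$. Lower semicontinuity of $\E$ follows from Lemma~\ref{lem:lsc}, and density from \eqref{eq:T1}. If $u,z$ have finite energy and $\delta=\dY(u,z)$, then $\Gamma_s(\delta,\delta)\le2e_s[u]+2e_s[z]$. So $\delta\in W^{1,2}$, with gradient bounded in terms of the two energies. The claims on $\E_\Omega$ now follow from two properties of $W^{1,2}_0(\Omega)$: it is weakly closed, and it contains every $f\in W^{1,2}$ such that $0\le f\le f'$ for some $f'\in W^{1,2}_0(\Omega)$.
\end{proof}

The following lemma is essentially contained in \cite{GN21}; we include its short proof.

\begin{lemma}\label{lem:lap}
Let $\sigma:=|\partial\E_\Omega|(u)<\infty$. Then the limits in Definition~\ref{def:lap} exist, $\int|\Delta u|^2\de\m=\sigma^2$, and every admissible $z$ satisfies
\begin{equation}\label{eq:subgr}
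\E(z)\ge\E(u)-\int|\Delta u|\,\dY(u,z)\de\m.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\sigma>0$. By Theorem~\ref{thm:GF}, $\D(u,w_t)\le\sigma t$ and $\E(w_t)=\E(u)-(\sigma^2-o(1))t$. By the definition of slope, $\D(u,w_t)/t\to\sigma$.

Let $t<t'\to0$, and let $z$ be the point of parameter $t/t'$ on the geodesic from $u$ to $w_{t'}$. Both $z$ and $w_t$ lie within $\sigma t$ of $u$. By convexity their midpoint has energy at most $\E(u)-(\sigma^2-o(1))t$, hence distance at least $(\sigma-o(1))t$ from $u$. Then \eqref{eq:conv} gives $\D(z,w_t)/t\to0$. Now $\dY(u,z)/t=\dY(u,w_{t'})/t'$ and, by Proposition~\ref{prop:structure}, $\xi^u(z)/t=\xi^u(w_{t'})/t'$. By \eqref{eq:xi}, both families in Definition~\ref{def:lap} are Cauchy.

For any admissible $z$ we have $\dY^2(w_t,z)-\dY^2(u,z)\ge-2\dY(u,z)\dY(u,w_t)$. Inserting this in \eqref{eq:EVI}, dividing by $2t$ and letting $t\downarrow0$ gives \eqref{eq:subgr}.
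\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $s=t/n$ and $v_k=T_s^ku$.

(i) Since $T_s$ and the flow are $1$-Lipschitz, it suffices to prove the convergence when $\E(u)<\infty$. By \eqref{eq:T2}, $\E(v_k)\le e^{2|K|t}\E(u)$ for $k\le n$. For $z$ of finite energy, \eqref{eq:var}, \eqref{eq:T1} and \eqref{eq:T3} give
\[
\D^2(v_{k+1},z)+4I(s)\E(v_{k+1})\le\D_s^2(v_k,z)\le\D^2(v_k,z)+2J(s)\big(\E(v_k)+\E(z)\big).
\]
Take $z=u_{ks}$, and add \eqref{eq:EVI} on $[ks,(k+1)s]$ with competitor $v_{k+1}$. As $I(s)$ and $J(s)$ equal $s+O(s^2)$, we get
\[
\D^2(v_{k+1},u_{(k+1)s})-\D^2(v_k,u_{ks})\le2s\big(\E(v_k)-\E(v_{k+1})+\E(u_{ks})-\E(u_{(k+1)s})\big)+Cs^2\E(u).
\]
Here $C$ depends only on $K$ and on an upper bound for $t$. Summing over $k$,
\begin{equation}\label{eq:rate}
\D^2(v_n,u_t)\le(4+Ct)\,\E(u)\,t/n.
\end{equation}
The $W_1$-contraction of the heat kernel and of the barycenter gives $\Lip(T_su)\le e^{-Ks}\Lip(u)$, as in \cite{Stu05}. This bound iterates and passes to the limit.

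(ii) By \eqref{eq:var} and \eqref{eq:T1}, for $1\le k\le n$,
\[
2I(s)\hs{v_k}^2\le\h_s(\dY^2(v_{k-1},q))-\dY^2(v_k,q).
\]
By \eqref{eq:T2} and Jensen's inequality, $\h_{(n-k)s}(\hs{v_k}^2)\ge e^{2K(n-k)s}\hs{v_n}^2$. Moreover
\begin{equation}\label{eq:Isum}
I(s)\sum_{k=1}^ne^{2K(n-k)s}=I(t).
\end{equation}
Applying $\h_{(n-k)s}$ to the first inequality and summing, we obtain the claimed estimate with $v_n$ in place of $u_t$. The case $q=o$ bounds $\E(v_n)$, so we can let $n\to\infty$ by Lemma~\ref{lem:lsc}. If $\hs{u_t}\le L$, then all the functions $\dY(u_t,q)$, $q\in Q$, are $L$-Lipschitz on a common set of full measure, and hence so is $u_t$.

(iii) Iterating \eqref{eq:T2} and using Lemma~\ref{lem:lsc} gives \eqref{eq:BEflow}, and therefore \eqref{eq:BLflow} for $N=\infty$. Let $N<\infty$. We show that for fixed $n$ the curve $U_t:=(T_{t/n})^nu$ is controlled by $u$. Replacing the factors $T_s$ by $T_{s'}$ one at a time and using \eqref{eq:contr}, we have
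\[
\dY(T_{s'}^nu,T_s^nu)\le\sum_{k=1}^n\h_{(n-k)s'}\big(\dY(T_{s'}v_{k-1},T_sv_{k-1})\big).
\]
By Proposition~\ref{prop:smoothing} and Lemma~\ref{lem:curves}, the curve $U$ is locally Lipschitz, and every weak limit point $\zeta$ of $\dY(U_t,U_{t+\eps})/\eps$ satisfies
\[
\zeta\le\frac1n\sum_{k=1}^n\h_{(n-k)s}\zeta_k
\]
for some functions $\zeta_k\ge0$ with $\hs{v_k}^2+c_N(s)\zeta_k^2\le e^{-2Ks}\h_s(\hs{v_{k-1}}^2)$. Apply $e^{-2K(n-k)s}\h_{(n-k)s}$ to the last inequality and sum over $k$:
\[
\hs{v_n}^2+c_N(s)\Sigma\le e^{-2Kt}\h_t(\hs u^2),\qquad\Sigma:=\sum_{k=1}^ne^{-2K(n-k)s}\h_{(n-k)s}(\zeta_k^2).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:Isum}, $\zeta^2\le\frac{I(t)}{n^2I(s)}\Sigma$, that is, $c_N(t)\zeta^2\le c_N(s)\Sigma$. So $U$ satisfies (b) of Lemma~\ref{lem:curves}, and hence (a). By \eqref{eq:rate} and Lemma~\ref{lem:lsc} on $\X\times[a,b]$, property (a) passes to the limit $n\to\infty$. Thus $(u_t)$ is controlled by $u$, and (b) for this curve is \eqref{eq:BLflow}.
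\end{proof}

To differentiate these estimates at $t=0$ we need the first variation of the energy. The next lemma is a version of the interpolation inequalities of \cite[\S2.4]{KS93}.

\begin{lemma}\label{lem:interp}
Let $u,z$ have finite energy, let $\delta=\dY(u,z)$, and let $\varphi\in\Lip_c(\X)$ take values in $[0,1]$. Let $[u,z]_\varphi(x)$ be the point of parameter $\varphi(x)$ on the geodesic from $u(x)$ to $z(x)$. Then
\begin{equation}\label{eq:interp}
\begin{split}
2\E([u,z]_\varphi)\le\int\Big(&(1-\varphi)\hs u^2+\varphi\hs z^2-\varphi(1-\varphi)|\nabla\delta|^2\\
&+2\nabla\varphi\cdot\xi^u(z)+\nabla\varphi\cdot\nabla(\varphi\delta^2)\Big)\de\m,
\end{split}
\end{equation}
and
\begin{equation}\label{eq:sum}
\int\nabla\varphi\cdot\big(\xi^u(z)+\xi^z(u)\big)\de\m=-\int\delta\,\nabla\varphi\cdot\nabla\delta\de\m.
\end{equation}
\end{lemma}

\begin{proof}
The functions $k\int_0^{1/k}\h_r\varphi\de r$ take values in $[0,1]$, have uniformly bounded gradients and converge to $\varphi$ in $W^{1,2}$. Each has bounded Laplacian. By lower semicontinuity and dominated convergence we may replace $\varphi$ by one of them, so that $\Gamma_s(\varphi,\varphi)\le C$.

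For $f\in W^{1,2}$ the functions $\Gamma_s(\varphi,f)$ are then bounded in $L^2$, and by \eqref{eq:Gamma} they converge weakly in $L^2$ to $\nabla\varphi\cdot\nabla f$. By the symmetry of $\mu_s$, for $f,f'\in W^{1,2}$,
\begin{equation}\label{eq:prod}
\int\Gamma_s(\varphi,ff')\de\m=\int\big(f\Gamma_s(\varphi,f')+f'\Gamma_s(\varphi,f)\big)\de\m\to\int\nabla\varphi\cdot\nabla(ff')\de\m.
\end{equation}
Put $a=\varphi(x)$, $b=\varphi(y)$ and $P(x,y):=\dY^2(u(y),z(x))-\dY^2(u(x),z(x))$. We claim that, for every $z\in L^2(\X,\Y)$,
\begin{equation}\label{eq:P}
\int(a-b)P\de\mu_s\to2\int\nabla\varphi\cdot\xi^u(z)\de\m.
\end{equation}
If $z$ is simple with values $q_j$, let $r=\dY(u,o)$ and $f_j=\dY^2(u,q_j)-r^2-\dY^2(o,q_j)$. These functions lie in $W^{1,2}$, and the left-hand side equals
\[
-\int\Gamma_s(\varphi,r^2)\de\m-\sum_j\int_{\{z=q_j\}}\Gamma_s(\varphi,f_j)\de\m.
\]
So \eqref{eq:P} follows from \eqref{eq:prod} and \eqref{eq:Gamma}. By \eqref{eq:resh}, replacing $z$ by $z'$ changes the left-hand side by at most $2\int\dY(z,z')(\Gamma_s(\varphi,\varphi)e_s[u])^{1/2}\de\m\le C\,\D(z,z')$. Together with \eqref{eq:xi}, this proves \eqref{eq:P} in general.

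Add \eqref{eq:P} to the same statement with $u$ and $z$ exchanged. The sum of the two kernels is $-2\delta^2(x)$ plus a symmetric function of $(x,y)$. Hence the left-hand sides add up to $-\int\Gamma_s(\varphi,\delta^2)\de\m$, and \eqref{eq:sum} follows from \eqref{eq:prod}.

Let now primes denote values at $y$. Put $P'=P(y,x)$, $A=\dY^2(u,u')$ and $B=\dY^2(z,z')$. Using \eqref{eq:conv} in both variables, we get
\begin{align*}
\dY^2([u,z]_\varphi,[u,z]'_\varphi)\le{}&(1-a)(1-b)A+abB+c(P+P')\\
&+\tfrac{a-b}2(P-P')+(a-b)(a\delta^2-b\delta'^2),
\end{align*}
where $c:=\frac{a+b}2-ab\ge\frac12\big(a(1-a)+b(1-b)\big)$. By \eqref{eq:resh}, $P+P'\le A+B-(\delta-\delta')^2$. Integrating against $\mu_s$, we obtain
\begin{align*}
\int e_s\big[[u,z]_\varphi\big]\de\m\le{}&\int\Big((1-\varphi)e_s[u]+\varphi e_s[z]-\varphi(1-\varphi)\Gamma_s(\delta,\delta)+\Gamma_s(\varphi,\varphi\delta^2)\Big)\de\m\\
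&+\int(a-b)P\de\mu_s.
\end{align*}
Now \eqref{eq:interp} follows from Corollary~\ref{cor:energy}, \eqref{eq:Gamma}, \eqref{eq:prod} and \eqref{eq:P}.
\end{proof}

Theorem~\ref{thm:flow} concerns the flow on all of $\X$, whereas the Laplacian in $\Omega$ is defined by the flow with Dirichlet conditions. In the interior the two agree to first order.

\begin{lemma}\label{lem:local}
Let $\E(u)<\infty$, and let $(u_t)$ and $(w_t)$ be the flows of $\E$ and $\E_\Omega$ from $u$. For every $\eta\in\Lip_c(\Omega)$ we have $\int\eta^2\dY^2(u_t,w_t)\de\m=O(t^3)$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
Assume $|\eta|\le1$, and put $\varphi=\eta^2$ and $\delta_t=\dY(u_t,w_t)$. Fix $t>0$ at which the locally Lipschitz curve $t\mapsto\delta_t\in L^2$ is differentiable. For $\eps<\frac12$ let $z=[u_t,w_t]_{\eps\varphi}$ and $z'=[w_t,u_t]_{\eps\varphi}$; the map $z'$ is admissible. The points $u_t,z,z',w_t$ lie on a geodesic in this order, so
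\[
\delta_{t+h}-\delta_t\le\big(\dY(u_{t+h},z)-\dY(u_t,z)\big)+\big(\dY(w_{t+h},z')-\dY(w_t,z')\big).
\]
Multiply by $\eps\varphi\delta_t=\dY(u_t,z)=\dY(w_t,z')$ and integrate. Using $2a(b-a)\le b^2-a^2$ and \eqref{eq:EVI} for the two flows, dividing by $h$ and letting $h\downarrow0$, we get
\[
\frac\eps2\frac{\dd}{\dd t}\int\varphi\delta_t^2\de\m\le\E(z)+\E(z')-\E(u_t)-\E(w_t).
\]
Apply Lemma~\ref{lem:interp} to $z$ and to $z'$, divide by $\eps$ and let $\eps\downarrow0$:
\[
\frac12\frac{\dd}{\dd t}\int\eta^2\delta_t^2\de\m\le-\int\big(\eta^2|\nabla\delta_t|^2+2\eta\delta_t\nabla\eta\cdot\nabla\delta_t\big)\de\m\le\int|\nabla\eta|^2\delta_t^2\de\m.
\]
Since $\delta_t\to0$ in $L^2$ as $t\downarrow0$, three applications of this inequality with nested cut-off functions give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bochner}]
Let $(u_t)$ be the flow of $\E$ from $u$, and write $g=\hs u$, $g_t=\hs{u_t}$. For $\varphi\in\Lip_c(\Omega)$ set
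\[
R(\varphi):=\int\big(\varphi|\Delta u|^2+\nabla\varphi\cdot\dd u^*\Delta u\big)\de\m.
\]
By Lemma~\ref{lem:local} and \eqref{eq:xi}, on the support of $\varphi$ we have
\begin{equation}\label{eq:limits}
\dY(u,u_t)/t\to|\Delta u|\ \text{ in }L^2,\qquad\xi^u(u_t)/t\to\dd u^*\Delta u\ \text{ in }L^1.
\end{equation}
Let $\varphi\ge0$. We bound the energy of the admissible map $[u,u_t]_{\eps\varphi}$ from below by \eqref{eq:subgr} and from above by \eqref{eq:interp}. Dividing by $\eps$ and letting $\eps\downarrow0$, we find
\[
\frac12\int\varphi(g^2-g_t^2)\de\m\le\int\big(\varphi|\Delta u|\dY(u,u_t)+\nabla\varphi\cdot\xi^u(u_t)\big)\de\m.
\]
Therefore
\begin{equation}\label{eq:key}
\limsup_{t\downarrow0}\frac1{2t}\int\varphi(g^2-g_t^2)\de\m\le R(\varphi).
\end{equation}

\emph{The gradient term.} Let $\eta\in\Lip_c(\Omega)$. By \eqref{eq:BEflow},
\begin{align*}
\int\eta^2(g^2-g_t^2)\de\m&\ge\int\eta^2\big(g^2-e^{-2Kt}(\h_tg)^2\big)\de\m\\
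&=2\int_0^te^{-2Kr}\int\Big(|\nabla(\eta\h_rg)|^2+(K\eta^2-|\nabla\eta|^2)(\h_rg)^2\Big)\de\m\de r.
\end{align*}
By \eqref{eq:key} and the lower semicontinuity of the Dirichlet integral, $\eta g\in W^{1,2}$ and
\[
\int\big(|\nabla(\eta g)|^2+(K\eta^2-|\nabla\eta|^2)g^2\big)\de\m\le R(\eta^2).
\]
So $g\in W^{1,2}_{\rm loc}(\Omega)$, and the linear functional
\[
\Lambda(\varphi):=R(\varphi)-\int\big(g\nabla g\cdot\nabla\varphi+K\varphi g^2\big)\de\m
\]
satisfies $\Lambda(\varphi)\ge\int\varphi|\nabla g|^2\de\m$ for $\varphi=\eta^2$. For a general $\varphi\ge0$, take $\eta=\chi\sqrt{\varphi+\eps}$, with $\chi\in\Lip_c(\Omega)$ equal to $1$ on the support of $\varphi$, and let $\eps\downarrow0$. This completes the proof when $N=\infty$.

\emph{The dimensional term.} Let $N<\infty$, and let $\varphi\in\Lip_c(\Omega)$ be non-negative with $\Delta\varphi\in L^\infty$. Since $(u_t)$ is controlled by $u$, for a.e.\ $t$
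\[
\frac1{2t}\int\varphi(g^2-g_t^2)\de\m\ge\frac{c_N(t)}{2t}\int\varphi|\partial_tu|^2\de\m+\int g^2\,\frac{\varphi-e^{-2Kt}\h_t\varphi}{2t}\de\m.
\]
As $t\downarrow0$, we have $c_N(t)/(2t)\to1/N$, and the last term tends to
\[
\int g^2\big(K\varphi-\tfrac12\Delta\varphi\big)\de\m=R(\varphi)-\Lambda(\varphi).
\]
Moreover $\dY(u,u_t)\le\int_0^t|\partial_ru|\de r$, so by \eqref{eq:limits} the essential upper limit of $\int\varphi|\partial_tu|^2\de\m$ is at least $\int\varphi|\Delta u|^2\de\m$. Hence \eqref{eq:key} gives
\[
\Lambda(\varphi)\ge\frac1N\int\varphi|\Delta u|^2\de\m.
\]
To remove the assumption on $\Delta\varphi$, approximate $\varphi$ by $\chi\,k\int_0^{1/k}\h_r\varphi\de r$. Here $\chi\in\Lip_c(\Omega)$ is non-negative, equals $1$ on the support of $\varphi$ and has bounded Laplacian; such cut-off functions exist for $N<\infty$, see \cite[Lemma 3.1]{MN19}.

Finally, write $\varphi=\theta\varphi+(1-\theta)\varphi$ with $\theta:\X\to[0,1]$ Lipschitz, and apply the first lower bound for $\Lambda$ to $\theta\varphi$ and the second to $(1-\theta)\varphi$. Letting $\theta$ converge a.e.\ to the indicator of $\{|\nabla g|^2\ge|\Delta u|^2/N\}$, we obtain
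\[
\Lambda(\varphi)\ge\int\varphi\max\big\{|\nabla g|^2,|\Delta u|^2/N\big\}\de\m,
\]
which is the weak form of \eqref{eq:bochner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cat1}]
The cone $\Y$ is $\CAT(0)$ \cite[II.3.14]{BH99}. We take $o\in\Z$, include the tip $0$ in $Q$, and put $g=\hs u$. To a point $p\in\Y$ of radius $r$, making an angle $\theta\in[0,\pi]$ with $u(x)$, we attach the numbers $\alpha=r\cos\theta-1$ and $\beta=r\sin\theta$. Then
\begin{equation}\label{eq:cone}
\dY^2(p,(1-\lambda)u(x))=(\alpha+\lambda)^2+\beta^2\qquad\text{for }\lambda\in[0,1].
\end{equation}

We first bound the slope of $\E_\Omega$. Let $z$ be admissible. The projection onto the closed unit ball of $\Y$ increases neither $\E(z)$ nor $\dY(u,z)$, so we may assume that $z$ takes values in this ball. Let $\alpha,\beta$ be the functions attached to $z$. For small $\eps>0$ let $z_\eps$ be the point of parameter $\eps$ on the geodesic from $u$ to $z$, and let $\hat z_\eps$ be its radial projection to $\Z$. The radius of $z_\eps$ is at least $1+\eps\alpha$, and $\dY(u,\hat z_\eps)\le\eps\beta/(1-2\eps)$. At radius $r$ the radial projection has local Lipschitz constant at most $1/r$. So Lemma~\ref{lem:chain} and the pointwise convexity of the energy density show that $\hat z_\eps$ is admissible and
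\begin{align*}
\E(\hat z_\eps)&\le\frac12\int\frac{(1-\eps)g^2+\eps\hs z^2}{(1+\eps\alpha)^2}\de\m\\
&=\E(u)+\eps\Big(\E(z)-\E(u)-\int_\Omega\alpha g^2\de\m\Big)+O(\eps^2).
\end{align*}
By the definition of $\sigma_0$, it follows that $\E(u)-\E(z)\le\sigma_0\|\beta\|_{L^2}+\|\alpha\|_{L^2}\|g^2\|_{L^2(\Omega)}$. Since $\alpha^2+\beta^2=\dY^2(u,z)$, the slope is finite, and by Lemma~\ref{lem:lap}
\begin{equation}\label{eq:coneup}
\int|\Delta u|^2\de\m\le\sigma_0^2+\int_\Omega g^4\de\m.
\end{equation}

Let now $\alpha_t$ be attached to the flow $w_t$ of $\E_\Omega$. Choose a sequence $t\downarrow0$ along which the limits of Definition~\ref{def:lap} hold a.e.\ and $\alpha_t^-/t\rightharpoonup a$ in $L^2$. For $\varphi\in\Lip_c(\Omega)$ with values in $[0,1]$, let $z=(1-\eps\varphi)u$. The formula for the cone distance and Corollary~\ref{cor:energy} give $\E(z)\le\E(u)-\eps\int\varphi g^2\de\m+O(\eps^2)$. On the other hand, \eqref{eq:EVI} and \eqref{eq:cone} give $-\eps\int\varphi a\de\m\le\E(z)-\E(u)$. Hence $a\ge g^2$ in $\Omega$.

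As $\dY(u,0)$ is constant, $\xi^u(0)=0$, and by Proposition~\ref{prop:structure} $\xi^u$ vanishes on the whole segment from $u(x)$ to $0$. By \eqref{eq:xi} and \eqref{eq:cone} with $\lambda=\alpha_t^-$, wherever $\dY(u,w_t)\le1$ we have
\[
|\xi^u(w_t)|^2+g^2(\alpha_t^-)^2\le g^2\dY^2(u,w_t).
\]
A weak limit does not exceed the pointwise upper limit, so dividing by $t^2$ we obtain
\[
|\dd u^*\Delta u|^2+g^6\le g^2|\Delta u|^2\qquad\text{a.e.\ in }\Omega.
\]
Together with \eqref{eq:coneup}, this shows that $\tau:=(|\Delta u|^2-g^4)^{1/2}$ is well defined and has the stated properties. The final inequality is Theorem~\ref{thm:bochner} for the target $\Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Since $K>0$, the measure $\m$ is finite. Put $\lambda=K/(1-1/N)$, and let $(u_t)$ be the flow of $\E$ from $u$, with slopes $\sigma_t$. For $t,h>0$, integrate \eqref{eq:BLflow} for the initial datum $u_t$. By Lemma~\ref{lem:lap} we get
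\[
2\E(u_{t+h})+c_N(h)\sigma_{t+h}^2\le2e^{-2Kh}\E(u_t).
\]
By Theorem~\ref{thm:GF}, letting $h\downarrow0$ gives $\sigma_t^2\ge2\lambda\E(u_t)$. As long as the energy is positive we therefore have, for a.e.\ $t$,
\[
-\frac{\dd}{\dd t}\sqrt{2\E(u_t)}=\frac{\sigma_t^2}{\sqrt{2\E(u_t)}}\ge\sqrt\lambda\,\sigma_t.
\]
So the flow has length at most $\sqrt{2\E(u)/\lambda}$, and its energy tends to zero. It converges to a map of zero energy, that is, to a constant $q$, and $\D^2(u,q)\le2\E(u)/\lambda$.
\end{proof}

\end{document}
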